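\documentclass{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Measure rigidity for the three-dot system and other group shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Measure rigidity, group shift, cellular automaton, entropy, function field}
\subjclass[2020]{37A15, 37A35, 37A44, 37B15}

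\begin{abstract}
Let $X$ be an abelian group shift over $\Z^d$ in which every shift has finite entropy and which has no virtually cyclic factor, for instance Ledrappier's three-dot system. We show that every invariant measure on $X$ is an average of Haar measures of cosets $x+Y_x$, where the random coset has zero entropy in every direction and the closed subgroup $Y_x$ depends only on an odometer factor. No mixing or total ergodicity is assumed. This is the counterpart in positive characteristic of the theorems of Rudolph and of Einsiedler and Lindenstrauss, and it reduces the description of the invariant measures to zero entropy. The odometer cannot be replaced by a finite factor.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

This paper is concerned with the probability measures which are invariant under several commuting automorphisms of a totally disconnected compact group. The basic example is Ledrappier's \emph{three-dot system} \cite{Le},
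\[
X_\triangle=\{x\in\F_2^{\Z^2}\,:\,x_n+x_{n+e_1}+x_{n+e_2}=0\text{ for all }n\in\Z^2\},
\]
on which $\Z^2$ acts by the shifts $(T^nx)_j=x_{j+n}$. Its dual group is the ring $\F_2[t^{\pm1},(1+t)^{-1}]$, and the two generators act on this ring as multiplication by $t$ and by $1+t$. Describing the invariant measures is therefore the function field version of Furstenberg's $\times2,\times3$ problem. The question goes back to Kitchens and Schmidt \cite{KiS}; see also \cite{Sch,Si,Bo}.

In characteristic zero the part of the problem which is visible to entropy has been solved. Rudolph \cite{Ru} and Johnson \cite{Jo} showed that Lebesgue measure is the only ergodic measure of positive entropy for two multiplicatively independent endomorphisms of the circle. After work of Katok and Spatzier \cite{KaS}, Einsiedler and Lindenstrauss \cite{EL1,EL2} treated all actions on tori and solenoids which have no virtually cyclic factor. They proved that an ergodic measure is an average of \emph{finitely many} measures, each invariant under a closed subgroup and of zero entropy modulo that subgroup.

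In positive characteristic the Frobenius map produces many more measures. Since $(1+t)^2=1+t^2$, the points of $X_\triangle$ which vanish on $2\Z^2$ form a subgroup of positive entropy, and the Haar measures of its shifts can be averaged to give an invariant measure. Examples of this kind are due to Kitchens and Schmidt \cite{KiS}, and Einsiedler \cite{E1} extended the construction to obtain uncountably many.

Accordingly, the known rigidity theorems make additional assumptions which exclude these examples. Host, Maass and Mart\'{\i}nez \cite{HMM} showed that an ergodic measure of positive entropy on $X_\triangle$ is Haar measure if it is ergodic for $T^{e_1}$ alone, or if $T^{e_1}$ and $T^{2e_1}$ have the same invariant sets. Pivato \cite{Pi} and Sablik \cite{Sa} proved results of this type for other algebraic cellular automata. Einsiedler \cite{E2} gave conditions under which an invariant measure on a zero-dimensional group is the Haar measure of a single coset. To our knowledge no description was available without such assumptions, even for $X_\triangle$.

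\subsection{Statement of results}

Let $d\ge2$ and let $G$ be a finite abelian group of exponent $b$. A \emph{group shift} is a closed shift-invariant subgroup $X\subseteq G^{\Z^d}$. These are precisely the expansive $\Z^d$-actions by automorphisms of zero-dimensional compact abelian groups. We say that $X$ has \emph{rank one} if every $T^n$ has finite topological entropy. A \emph{virtually cyclic factor} is an infinite quotient $X/X'$ by a closed invariant subgroup, such that the image of $\Z^d$ in $\operatorname{Aut}(X/X')$ has a cyclic subgroup of finite index. Such factors are essentially actions of a single map, and have no rigidity. For a subgroup $\Gamma\le\Z^d$, write $\cI(\Gamma)$ for the $\sigma$-algebra of $\Gamma$-invariant sets.

\begin{thm}\label{thm:main}
Let $X\subseteq G^{\Z^d}$ be an infinite group shift of rank one with no virtually cyclic factor. There is an integer $m=m(X)\ge1$ with the following property. For every invariant probability measure $\mu$ there is a measurable map $x\mapsto Y_x$ into the closed subgroups of $X$, with $Y_{T^nx}=T^nY_x$ a.e., such that, if $\cP$ is the $\sigma$-algebra generated by $x\mapsto x+Y_x$, then:
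\begin{enumerate}
\item The conditional measure of $\mu$ given $\cP$ is, at a.e.\ $x$, the Haar measure of $x+Y_x$.
\item Every $T^n$ has zero entropy on $\cP$. Moreover $\cP$ is the Pinsker algebra of $T^n$ for all $n$ outside finitely many subgroups of rank at most $d-2$.
\item The map $x\mapsto Y_x$ is measurable with respect to $\bigvee_{k\ge0}\cI(mb^k\Z^d)$.
\end{enumerate}
For $X=X_\triangle$ one can take $m=1$.
\end{thm}

Conversely, any invariant distribution on cosets gives an invariant measure on $X$ by averaging Haar measures. Thus the theorem describes the invariant measures up to a process of zero entropy. Like the results in characteristic zero, it does not classify that process.

When $\mu$ is ergodic, the $\sigma$-algebra in (3) is an odometer factor, and $Y_x$ is a function of the position of $x$ in it, which we call the \emph{phase}. For $X_\triangle$ the phase lies in a quotient of $\Z_2^2$, where $\Z_2$ denotes the $2$-adic integers.

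We do not assume that $X$ is irreducible, or that $b$ is prime. In particular the class of systems in the theorem is closed under products, so the theorem applies to their joinings. Through natural extensions, it also applies to multiplication by two multiplicatively independent polynomials on $\F_q((1/t))/\F_q[t]$.

If there is no phase, we obtain the same conclusion as in characteristic zero.

\begin{cor}\label{cor:nophase}
If in addition $\mu$ is ergodic for $mb\Z^d$, then there is a closed invariant subgroup $Y$ such that $\mu$ is invariant under translation by $Y$, and every $T^n$ has zero entropy on $X/Y$. In particular, an invariant measure on $X_\triangle$ which is ergodic for $2\Z^2$ and has positive entropy for some $T^n$ is Haar measure.
\end{cor}

The last assertion is close to the results of \cite{HMM,E2}. The next one concerns arbitrary subshifts, and so needs a theorem about arbitrary measures.

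\begin{cor}\label{cor:sets}
A closed invariant subset of $X_\triangle$ on which $T^{e_1}$ has positive topological entropy contains a coset of an infinite closed subgroup.
\end{cor}

Finally, a variant of the constructions in \cite{KiS,E1} shows that infinitely many values of $k$ are needed in Theorem \ref{thm:main}(3).

\begin{prop}\label{pro:sharp}
For every $h\in[0,\log2]$ there is an ergodic measure $\mu$ on $X_\triangle$ with $h_\mu(T^{e_1})=h$. If $h/\log2$ is irrational, the distribution of $Y_x$ has no atoms.
\end{prop}

\subsection{Methods}

We condition $\mu$ on the coordinates in a half-space, and view the conditional measure from the point $x$. Shifts parallel to the boundary act on this local picture through a profinite group, so its Fourier coefficients are periodic functions for those shifts. If these periodic functions are themselves determined by the half-space, the coefficients can only be $0$ or $1$. The use of an isometric direction goes back to \cite{KaS}, and periodicity of conditional measures is central in \cite{HMM}.

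In place of an ergodicity assumption we use a linear relation between the entropies attached to different half-spaces. It implies that a factor which is determined by enough half-spaces is determined by all of them. This relation, and its use to avoid ergodicity assumptions, are modeled on \cite{EL1,EL2}. We give a direct proof for group shifts, by computing the entropy of a large Riemann--Roch space in two ways. A second application, relative to the tail of one half-space, shows that the subgroups have discrete spectrum in every direction and not only along the boundary. This identifies the phase.

\subsection{Related questions}

The periodicity which we use comes from the fact that a half-space determines the next layer of coordinates up to finitely many choices. This fails when the shifts have infinite entropy.

\begin{problem}
Is there a version of Theorem \ref{thm:main} for group shifts in which the logarithm of the number of patterns in a cube of side $n$ grows like $n^k$, where $1<k<d$?
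\end{problem}

The subgroups used for Proposition \ref{pro:sharp} are limits of periodic ones, and we do not know whether this is always so.

\begin{problem}
Is the map $x\mapsto Y_x$ always a limit in probability of equivariant maps which take finitely many values?
\end{problem}

\subsection{Organization}

Section \ref{sec:main} introduces the half-space entropies, states their properties, and deduces Theorem \ref{thm:main} and its corollaries. Section \ref{sec:entropy} proves these properties, as well as Proposition \ref{pro:sharp}. We use standard entropy theory \cite{Ro}, commutative algebra \cite{Eis}, and the Riemann--Roch theorem \cite{St}.

\section{Main elements of the proofs}\label{sec:main}

From now on $X$ is as in Theorem \ref{thm:main} and $\mu$ is an invariant probability measure. Sets and $\sigma$-algebras are taken modulo null sets, and ``invariant'' refers to all of $\Z^d$ unless a subgroup is named.

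\subsection{Half-spaces and their entropy}

Let $M$ be the dual group of $X$, written additively, and let $\chi_f$ be the character corresponding to $f\in M$. The rule $\chi_{u^nf}=\chi_f\circ T^n$ makes $M$ a module over $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$. It is generated by the finite group $F_0$ of characters coming from the coordinate $x_0$. Since $bM=0$, finitely generated subgroups of $M$ are finite. For a subgroup $E\subseteq M$, let $\sigma(E)$ be the $\sigma$-algebra generated by its characters.

A \emph{direction} is a surjective homomorphism $\ell:\Z^d\to\Z$. We identify it with a primitive integer vector, of Euclidean length $|\ell|$. For $r\in\Z$ put
\[
M_\ell(r)=\sum_{\ell(n)\le r}u^nF_0,\qquad \cB_\ell(r)=\sigma(M_\ell(r)).
\]
Thus $\cB_\ell(r)$ is generated by the coordinates in a half-space. It increases to the Borel algebra as $r\to\infty$, and $T^{-n}\cB_\ell(r)=\cB_\ell(r+\ell(n))$.

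\begin{defn}
For an invariant $\sigma$-algebra $\cA$, the \emph{half-space entropy} and the \emph{tail} in direction $\ell$, relative to $\cA$, are
\[
\eta_\ell(\cA)=H_\mu\bigl(\cB_\ell(1)\,|\,\cB_\ell(0)\vee\cA\bigr),\qquad
\cT_\ell(\cA)=\bigcap_{r\in\Z}\bigl(\cB_\ell(r)\vee\cA\bigr).
\]
We write $\cT_\ell$ when $\cA$ is trivial. Note that the tails are invariant.
\end{defn}

The next theorem is proved in Section \ref{sec:entropy}.

\begin{thm}\label{thm:entropy}
There are a nonempty finite set $\cL$ of directions, a finite set $I$, and numbers $\lambda_{i,\ell}\ge0$ for $i\in I$, $\ell\in\cL$, all depending only on $X$, such that:
\begin{enumerate}
\item Each set $\cL_i=\{\ell\in\cL:\lambda_{i,\ell}>0\}$ contains two linearly independent directions.
\item The groups $M_\ell(1)/M_\ell(0)$, $\ell\in\cL$, and $L_\tau=\bigcap_{\ell\in\cL}M_\ell(\lfloor\tau|\ell|\rfloor)$, $\tau>0$, are finite.
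\item For every invariant $\cA$, as $\tau\to\infty$,
\[
H_\mu(\sigma(L_\tau)\,|\,\cA)=\tau\sum_{\ell\in\cL}|\ell|\,\eta_\ell(\cA)+o(\tau).
\]
\item There are numbers $\kappa_i(\cA)$, non-increasing in the invariant $\sigma$-algebra $\cA$, with
\[
\eta_\ell(\cA)=\sum_{i\in I}\kappa_i(\cA)\lambda_{i,\ell}\qquad\text{for all }\ell\in\cL.
\]
\end{enumerate}
For $X_\triangle$ one can take $\cL=\{(-1,0),(0,-1),(1,1)\}$, and each $M_\ell(1)/M_\ell(0)$ has order $2$.
\end{thm}

\subsection{Comparison of tails}

Call a set $\cL'\subseteq\cL$ \emph{sufficient} if it meets every $\cL_i$. By Theorem \ref{thm:entropy}(1), the set $\cL\setminus\{\pm\ell\}$ is sufficient for every $\ell$.

\begin{prop}\label{pro:tails}
Let $\cA\subseteq\cA'$ be invariant $\sigma$-algebras. If $\cA'\subseteq\cT_\ell(\cA)$ for all $\ell$ in a sufficient set, then the same holds for all $\ell\in\cL$.
\end{prop}

\begin{proof}
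For $\ell$ in the sufficient set we have $\cB_\ell(0)\vee\cA'=\cB_\ell(0)\vee\cA$, so
\[
0=\eta_\ell(\cA)-\eta_\ell(\cA')=\sum_i\bigl(\kappa_i(\cA)-\kappa_i(\cA')\bigr)\lambda_{i,\ell}.
\]
All terms are non-negative. By sufficiency $\kappa_i(\cA)=\kappa_i(\cA')$ for every $i$, and hence $\eta_\ell(\cA)=\eta_\ell(\cA')$ for every $\ell\in\cL$.

Fix $\ell\in\cL$ and $r<s$. By the chain rule and invariance,
\[
H_\mu(\cB_\ell(s)\,|\,\cB_\ell(r)\vee\cA)=(s-r)\eta_\ell(\cA)=H_\mu(\cB_\ell(s)\,|\,\cB_\ell(r)\vee\cA'),
\]
and these numbers are finite. So $\cB_\ell(s)$ and $\cA'$ are conditionally independent over $\cB_\ell(r)\vee\cA$. For bounded $\cA'$-measurable $\varphi$ this gives
\[
\E(\varphi\,|\,\cB_\ell(s)\vee\cA)=\E(\varphi\,|\,\cB_\ell(r)\vee\cA).
\]
As $s\to\infty$ the left side tends to $\varphi$. Thus $\cA'\subseteq\cB_\ell(r)\vee\cA$ for every $r$.
\end{proof}

We now define
\[
\cP=\bigcap_{\ell\in\cL}\cT_\ell.
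\]
This will be the $\sigma$-algebra of Theorem \ref{thm:main}.

\begin{prop}\label{pro:pinsker}
Every $T^n$ has zero entropy on $\cP$. If $\{\ell\in\cL:\ell(n)\ne0\}$ is sufficient, then $\cP$ is the Pinsker algebra of $T^n$.
\end{prop}

\begin{proof}
Since $\cP\subseteq\cB_\ell(0)$, conditioning on $\cP$ does not change $\eta_\ell$ for $\ell\in\cL$. Theorem \ref{thm:entropy}(3) therefore gives
\begin{equation}\label{eq:info}
H_\mu(\sigma(L_\tau))-H_\mu(\sigma(L_\tau)\,|\,\cP)=o(\tau).
\end{equation}
Let $Q$ be a finite $\cP$-measurable partition and $\varepsilon>0$. Choose $c$ so that the entropy of $Q$ given the coordinates $x_j$, $|j|\le c$, is less than $\varepsilon$. Put $Q_N=\bigvee_{0\le k<N}T^{-kn}Q$ and $\tau=c+N|n|$. As $L_\tau$ contains $u^jF_0$ for $|j|\le\tau$, we have $H_\mu(Q_N\,|\,\sigma(L_\tau))\le N\varepsilon$. The mutual information of $Q_N$ and $\sigma(L_\tau)$ is at most the left side of \eqref{eq:info}. Hence $H_\mu(Q_N)\le N\varepsilon+o(N)$, which proves the first claim.

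For the second we use the following theorem of Rokhlin and Sinai \cite[\S12]{Ro}: if $S$ is an invertible measure preserving map and $\mathcal C$ is a $\sigma$-algebra such that $S^k\mathcal C$ increases to the full algebra, then $\mathcal C$ contains the Pinsker algebra of $S$. When $\ell(n)\ne0$ this applies to $\mathcal C=\cB_\ell(r)$ and one of $S=T^{\pm n}$. So the Pinsker algebra of $T^n$, which is invariant, lies in $\cT_\ell$ for all such $\ell$. By Proposition \ref{pro:tails} it lies in $\cP$.
\end{proof}

\subsection{A zero-one law for Fourier coefficients}

The group $\ker\ell$ acts on the finite group $M_\ell(1)/M_\ell(0)$. Choose $m_0\ge1$ so that $m_0\ker\ell$ acts trivially on it for every $\ell\in\cL$, and put
\[
\Gamma_{\ell,k}=m_0b^k\ker\ell,\qquad \cZ_\ell=\bigvee_{k\ge0}\cI(\Gamma_{\ell,k}).
\]

\begin{lem}\label{lem:frob}
For $f\in M$, $\ell\in\cL$ and $r\in\Z$ there is a $k$ such that $u^nf-f\in M_\ell(r)$ for all $n\in\Gamma_{\ell,k}$.
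\end{lem}

\begin{proof}
Choose $j\ge1$ with $f\in M_\ell(r+j)$. Since $b^k$ divides $i\binom{b^k}{i}$, we can choose $k$ so that $b$ divides $\binom{b^k}{i}$ for $1\le i<j$. For $n\in m_0\ker\ell$, the element $w=u^n-1$ maps $M_\ell(1)$ into $M_\ell(0)$, and hence $M_\ell(s)$ into $M_\ell(s-1)$ for all $s$. In the expansion
\[
u^{b^kn}f-f=\sum_{i\ge1}\binom{b^k}{i}w^if
\]
the terms with $i<j$ vanish, and the others lie in $M_\ell(r)$.
\end{proof}

\begin{lem}\label{lem:periodic}
$\cZ_\ell\subseteq\cP$ for every $\ell\in\cL$.
\end{lem}

\begin{proof}
Let $\varphi\in L^2(\mu)$ be $\Gamma_{\ell,k}$-invariant and let $\ell'\ne\pm\ell$. There is an $n\in\Gamma_{\ell,k}$ with $\ell'(n)>0$. The distance from $\varphi$ to $L^2(\cB_{\ell'}(r))$ is periodic in $r$, with period $\ell'(n)$, and tends to $0$ as $r\to\infty$. So it vanishes identically, and $\cZ_\ell\subseteq\cT_{\ell'}$. Since $\cZ_\ell$ is invariant and $\cL\setminus\{\pm\ell\}$ is sufficient, Proposition \ref{pro:tails} applies.
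\end{proof}

\begin{prop}\label{pro:01}
For $f\in M$ and $\ell\in\cL$ there is a set $E_\ell(f)\in\cZ_\ell$ with
\begin{equation}\label{eq:01}
\E(\chi_f\,|\,\cT_\ell)=1_{E_\ell(f)}\,\chi_f.
\end{equation}
If $E(f)=\bigcap_{\ell\in\cL}E_\ell(f)$, then $\E(\chi_f\,|\,\cP)=1_{E(f)}\,\chi_f$.
\end{prop}

\begin{proof}
Let $g_r=\overline{\chi_f}\cdot\E(\chi_f\,|\,\cB_\ell(r))$, and take $k$ from Lemma \ref{lem:frob}. For $n\in\Gamma_{\ell,k}$ the map $T^n$ preserves $\cB_\ell(r)$, and $\chi_f\circ T^n$ is the product of $\chi_f$ and a $\cB_\ell(r)$-measurable character. Therefore $g_r\circ T^n=g_r$. By Lemma \ref{lem:periodic}, $g_r$ is $\cB_\ell(r)$-measurable. Conditioning both sides of
\[
\E(\chi_f\,|\,\cB_\ell(r))=g_r\chi_f
\]
on $\cB_\ell(r)$ now gives $g_r\chi_f=g_r^2\chi_f$. So $g_r$ is the indicator of a set in $\cZ_\ell$. Letting $r\to-\infty$, the reverse martingale theorem gives \eqref{eq:01}.

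The sets $E_\ell(f)$ belong to $\cP$. By \eqref{eq:01}, the function $1_{E(f)}\chi_f$ is measurable for every $\cT_\ell$, and hence for $\cP$. Thus $\E(\chi_f\,|\,\cP)=\chi_f$ on $E(f)$. Conditioning \eqref{eq:01} on $\cP$ shows that $\E(\chi_f\,|\,\cP)$ vanishes outside each $E_\ell(f)$.
\end{proof}

\subsection{The phase}

So far we have controlled $E_\ell(f)$ only along $\ker\ell$. Choose $m_1\ge1$ so that $m_1\Z^d\subseteq\ker\ell+\ker\ell'$ whenever $\ell,\ell'\in\cL$ and $\ell'\ne\pm\ell$. Put
\[
m=m_0m_1,\qquad\cZ=\bigvee_{k\ge0}\cI(mb^k\Z^d).
\]
For $X_\triangle$, the last sentence of Theorem \ref{thm:entropy} allows us to take $m_0=m_1=1$.

\begin{prop}\label{pro:phase}
$E_\ell(f)\in\cZ$ for all $f\in M$ and $\ell\in\cL$.
\end{prop}

\begin{proof}
For $\ell'\in\cL\setminus\{\pm\ell\}$ and $r\in\Z$ let
\[
B(\ell',r)=\bigcup_{f'\in M_{\ell'}(r)}E_\ell(f-f'),
\]
and let $B$ be the intersection of all these sets. Then $B\in\cZ_\ell\subseteq\cT_\ell$ and $E_\ell(f)\subseteq B$. We show that $B\in\cZ$ and that $B=E_\ell(f)$.

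From \eqref{eq:01} we have $T^{-n}E_\ell(f'')=E_\ell(u^nf'')$ for all $n$ and $f''$. By Lemma \ref{lem:frob}, some $\Gamma_{\ell',j}$ preserves the coset $f+M_{\ell'}(r)$, and so preserves $B(\ell',r)$. For $k\ge j$ the function
\[
\E\bigl(1_{B(\ell',r)}\,|\,\cI(\Gamma_{\ell,k})\bigr)
\]
is therefore invariant under $\Gamma_{\ell,k}+\Gamma_{\ell',k}$, which contains $mb^k\Z^d$. As $k\to\infty$ it converges to $1_{B(\ell',r)}$, because $B(\ell',r)\in\cZ_\ell$. Hence $B\in\cZ$.

Next fix $\ell'$ and $r$. The set $B$ is covered by the countably many sets $B\cap E_\ell(f-f')\in\cT_\ell$, where $f'\in M_{\ell'}(r)$. On such a set
\[
\chi_f=\chi_{f'}\cdot\E(\chi_{f-f'}\,|\,\cT_\ell).
\]
So $1_B\chi_f$ is measurable for $\cB_{\ell'}(r)\vee\cT_\ell$. As $\ell'$ and $r$ were arbitrary, it is measurable for
\[
\cA'=\bigcap_{\ell'\in\cL\setminus\{\pm\ell\}}\cT_{\ell'}(\cT_\ell).
\]
Proposition \ref{pro:tails} with $\cA=\cT_\ell$ gives $\cA'\subseteq\cT_\ell(\cT_\ell)=\cT_\ell$. Consequently
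\[
1_B\chi_f=\E(1_B\chi_f\,|\,\cT_\ell)=1_B1_{E_\ell(f)}\chi_f,
\]
and $B=E_\ell(f)$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu_x$ be the conditional measure given $\cP$, and put
\[
A_x=\{f\in M:x\in E(f)\}.
\]
Since $M$ is countable, Proposition \ref{pro:01} shows that for a.e.\ $x$ the translate of $\mu_x$ by $-x$ has Fourier transform $1_{A_x}$. The set where the Fourier transform of a probability measure equals $1$ is a group. So $A_x$ is a group, and this translate is the Haar measure of the annihilator $Y_x=A_x^\perp$.

The algebra $\cP$ is generated by $x\mapsto\mu_x$, and hence by $x\mapsto x+Y_x$. Its invariance gives $Y_{T^nx}=T^nY_x$. This proves (1). Part (2) is Proposition \ref{pro:pinsker}: the exceptional $n$ lie in the groups $\bigcap_{\ell\in\cL_i}\ker\ell$, which have rank at most $d-2$. Part (3) is Proposition \ref{pro:phase}.
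\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nophase}]
Suppose some $\cI(mb^k\Z^d)$ is non-trivial. Then there is an eigenfunction of constant modulus whose eigenvalue is a non-trivial character of $\Z^d/mb^k\Z^d$. Some power of it has an eigenvalue of prime order dividing $mb$, contrary to the hypothesis. So $\cZ$ is trivial, $Y_x$ is a constant $Y$, and $\cP$ is the Borel algebra of $X/Y$.

For $X_\triangle$, the annihilator of $Y$ is an ideal of $\F_2[t^{\pm1},(1+t)^{-1}]$. If it is non-zero then it has finite index, so $Y$ is finite and every $T^n$ has zero entropy. Otherwise $Y=X_\triangle$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Let $Z$ be the set. By the variational principle it carries a $T^{e_1}$-invariant measure $\nu$ of positive entropy. Each row of a point of $X_\triangle$ determines the rows above it. Hence there is a $c>0$ such that all sufficiently low rows have entropy at least $c$ under $\nu$. The entropy of row $0$ is an affine and upper semicontinuous function of the measure. So any limit point of $\frac1N\sum_{0\le k<N}T^{-ke_2}\nu$ is an invariant measure on $Z$ of positive entropy for $T^{e_1}$.

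Let $\mu$ be an ergodic component of positive entropy. The order of $Y_x$ is a.e.\ constant, and it is infinite, since otherwise $\mu$ would be a finite extension of $\cP$. By Theorem \ref{thm:main}(1), $x+Y_x\subseteq Z$ for a.e.\ $x$.
\end{proof}

\section{Computation of the half-space entropies}\label{sec:entropy}

The first five subsections prove Theorem \ref{thm:entropy}. The description of rank one actions by global fields is due to Einsiedler and Lind \cite{ELi}; we derive the form that we need.

\subsection{Reduction to function fields}\label{sub:fields}

The finitely generated module $M$ has a finite filtration with quotients $R/\mathfrak p$, where $\mathfrak p$ is prime. Each has a fraction field $K$ of some characteristic $p$ dividing $b$.

The transcendence degree of $K$ is at most $1$. Otherwise two of the generators, say $u_1$ and $u_2$, are algebraically independent in $K$. If $F\subseteq M$ is the group generated by lifts of $1,u_2,\dots,u_2^{j-1}$, then $|\sum_{0\le k<N}u_1^kF|\ge p^{jN}$. So $T^{e_1}$ has entropy at least $j\log p$ for every $j$, contrary to the rank one assumption.

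If the transcendence degree is $0$ then $R/\mathfrak p$ is finite. If it is $1$, let $S$ be the finite, nonempty set of places of $K$ at which some $u_j$ is not a unit. The integral closure of $R/\mathfrak p$ is
\[
O=\{f\in K:\ord_vf\ge0\text{ for }v\notin S\}.
\]
It is a finitely generated $R/\mathfrak p$-module, so $cO\subseteq R/\mathfrak p$ for some $c\ne0$. This non-zero ideal has finite index and is isomorphic to $O$ as an $R$-module. Inserting these ideals, we obtain a filtration by submodules
\[
0=M_0\subseteq M_1\subseteq\dots\subseteq M_s=M
\]
in which each $M_i/M_{i-1}$ is either finite or isomorphic to such a ring $O_i\subseteq K_i$, with set of places $S_i$. Let $I$ be the set of indices of the second kind. It is nonempty because $X$ is infinite.

For $v\in S_i$ write $-\ord_v(u^n)=a_v\ell_v(n)$, where $a_v\ge1$ and $\ell_v$ is a direction. Let $k_v$ be the residue field. Let $\cL$ be the set of all the $\ell_v$, for all $i\in I$, and put
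\[
\lambda_{i,\ell}=\sum_{v\in S_i\,:\,\ell_v=\ell}a_v\log|k_v|.
\]

Suppose that $\cL_i\subseteq\{\pm\ell\}$. For $n\in\ker\ell$ the element $u^n\in K_i$ then has no zeros or poles, and lies in the finite field of constants. So the image of $\Z^d$ in $K_i^\times$ is virtually cyclic. All the rings $R/\mathfrak p$ in the prime filtration have dimension at most $1$. Hence the prime belonging to $K_i$ is minimal in the support of $M$, and is an associated prime. The corresponding submodule $R/\mathfrak p\subseteq M$ is dual to a virtually cyclic factor, which we have excluded. This proves Theorem \ref{thm:entropy}(1).

For $X_\triangle$ we have $M=O\subseteq\F_2(t)$. The places $t=0,1,\infty$ give the directions $(-1,0)$, $(0,-1)$, $(1,1)$. The corresponding groups $M_\ell(0)$ are
\[
\F_2[t,(1+t)^{-1}],\qquad\F_2[t^{\pm1}],\qquad\F_2[t^{-1},(1+t^{-1})^{-1}],
\]
and each has index $2$ in $M_\ell(1)$. This proves the last sentence of the theorem.

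\subsection{Lattices}

Let $W=M_j/M_i$ for some $i\le j$, and let $\ell\in\cL$. The monomials $u^n$ with $\ell(n)\le0$ span a Noetherian subring $R_\ell\subseteq R$. An \emph{$\ell$-lattice} in $W$ is a finitely generated $R_\ell$-submodule $\Lambda$ with $\bigcup_nu^n\Lambda=W$. We put $\Lambda(r)=u^n\Lambda$ for any $n$ with $\ell(n)=r$. These groups increase to $W$.

For example, $M_\ell(0)$ is an $\ell$-lattice in $M$. The intersection of a lattice with a submodule, and its image in a quotient, are again lattices. By finite generation, any two $\ell$-lattices satisfy
\begin{equation}\label{eq:comm}
\Lambda(-c)\subseteq\Lambda'\subseteq\Lambda(c)\qquad\text{for some }c.
\end{equation}
In $O_i$ we have the \emph{standard} lattice, given by
\[
O_{i,\ell}(r)=\{f\in O_i:\ord_vf\ge-a_vr\text{ for all }v\in S_i\text{ with }\ell_v=\ell\}.
\]
It is finitely generated because $O_{i,\ell}(0)$ is the integral closure in $K_i$ of the image of $R_\ell$.

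Given an $\ell$-lattice $\Lambda_\ell\subseteq W$ for each $\ell\in\cL$, and $D\in\Z^{\cL}$, put
\[
L(D)=\bigcap_{\ell\in\cL}\Lambda_\ell(D_\ell).
\]
For the standard lattices in $O_i$, this is the Riemann--Roch space of the divisor $\sum_{v\in S_i}a_vD_{\ell_v}v$. Write $\deg D=\sum_\ell\lambda_{i,\ell}D_\ell$ in this case. The Riemann--Roch theorem gives constants $c_0,c_1$ such that
\begin{equation}\label{eq:RR}
\log|L(D)|=\deg D+c_0\qquad\text{whenever }\deg D\ge c_1.
\end{equation}

\begin{lem}\label{lem:finite}
For any $W$ and any lattices $\Lambda_\ell$ in it, $\log|L(D)|=O(1+\|D\|_\infty)$, and the groups $\Lambda_\ell(1)/\Lambda_\ell(0)$ are finite.
\end{lem}

\begin{proof}
The filtration of $W$ induces one on $L(D)$. By \eqref{eq:comm}, the piece of $L(D)$ in a quotient $O_k$ lies in $\bigcap_\ell O_{k,\ell}(D_\ell+c)$, with $c$ independent of $D$. The first claim now follows from \eqref{eq:RR}.

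Let $F\subseteq\Lambda_\ell(1)$ be a finite group whose image modulo $\Lambda_\ell(0)$ has order $a$, and fix $n$ with $\ell(n)=1$. The group $\sum_{0\le k<N}u^{kn}F$ has order at least $a^N$. It lies in some $L(D)$ with $\|D\|_\infty\le CN+O_F(1)$, where $C$ does not depend on $F$. Letting $N\to\infty$ bounds $a$ independently of $F$.
\end{proof}

This proves Theorem \ref{thm:entropy}(2).

For a subgroup $E\subseteq W$, let $\sigma(E)$ be generated by the preimage of $E$ in $M_j$. If $\cA$ is invariant and $(E+E')/E'$ is finite, write
\[
H_\cA(E\,|\,E')=H_\mu(\sigma(E)\,|\,\sigma(E')\vee\cA),\qquad H_\cA(E)=H_\cA(E\,|\,0).
\]
This is the conditional entropy of a finite partition. It is at most $\log|(E+E')/E'|$, and is unchanged when $E$ and $E'$ are both multiplied by $u^n$. For an $\ell$-lattice $\Lambda$ define
\[
\eta_\ell(W,\cA)=H_\cA(\Lambda(1)\,|\,\Lambda(0)).
\]
This does not depend on $\Lambda$. Indeed, if $\Lambda,\Lambda'$ give the values $\eta,\eta'$, then the chain $\Lambda(-c)\subseteq\Lambda'(0)\subseteq\Lambda'(r)\subseteq\Lambda(r+c)$ shows that $r\eta'\le(r+2c)\eta$ for all $r>0$, and the situation is symmetric. In particular $\eta_\ell(M,\cA)=\eta_\ell(\cA)$, and $\eta_\ell(W,\cA)=0$ when $W$ is finite.

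\subsection{Growing a polytope}

Let $D^\tau\in\Z^\cL$ have coordinates $\lfloor\tau|\ell|\rfloor$. The inequalities $\ell(n)\le D^\tau_\ell$ describe a polytope which is nearly circumscribed about the ball of radius $\tau$, so each of its faces is large. For this reason the contributions of the faces can be computed separately.

\begin{lem}\label{lem:polytope}
For any $W$, any lattices $\Lambda_\ell$ in it, and any invariant $\cA$,
\[
H_\cA(L(D^\tau))=\tau\sum_{\ell\in\cL}|\ell|\,\eta_\ell(W,\cA)+o(\tau).
\]
\end{lem}

\begin{proof}
As $\tau$ increases, the coordinates of $D^\tau$ increase in unit steps; we order simultaneous steps arbitrarily. Coordinate $\ell$ makes $\tau|\ell|+O(1)$ steps by time $\tau$. By the chain rule, it is enough to show that for a step from $D$ to $D+e_\ell$ at time $\tau$,
\begin{equation}\label{eq:step}
H_\cA(L(D+e_\ell)\,|\,L(D))\longrightarrow\eta_\ell(W,\cA)\qquad\text{as }\tau\to\infty.
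\end{equation}

Fix a finite group $F$ with $F+\Lambda_\ell(0)=\Lambda_\ell(1)$, and any finite group $F'\subseteq\Lambda_\ell(0)$. Choose $n\in\Z^d$ with $\ell(n)=D_\ell$ at bounded distance from $\tau\ell/|\ell|$. For $\ell'\in\cL\setminus\{\ell\}$,
\[
D_{\ell'}-\ell'(n)=\tau\Bigl(|\ell'|-\frac{\ell'\cdot\ell}{|\ell|}\Bigr)+O(1)\longrightarrow\infty,
\]
since distinct directions are not positive multiples of each other. So for large $\tau$ we have $u^n(F+F')\subseteq\Lambda_{\ell'}(D_{\ell'})$ for all these $\ell'$. It follows that
\[
u^nF'\subseteq L(D)\subseteq u^n\Lambda_\ell(0),\qquad L(D+e_\ell)=L(D)+u^nF.
\]
For the equality, subtract from an element of $L(D+e_\ell)$ an element of $u^nF$ which is congruent to it modulo $\Lambda_\ell(D_\ell)$. Therefore
\[
\eta_\ell(W,\cA)=H_\cA(F\,|\,\Lambda_\ell(0))\le H_\cA(L(D+e_\ell)\,|\,L(D))\le H_\cA(F\,|\,F').
\]
As $F'$ increases to $\Lambda_\ell(0)$, the right side tends to the left by the martingale theorem. This proves \eqref{eq:step}.
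\end{proof}

The case $W=M$ is Theorem \ref{thm:entropy}(3).

\subsection{Additivity}

\begin{lem}\label{lem:add}
For $1\le j\le s$ and $\ell\in\cL$,
\[
\eta_\ell(M_j,\cA)=\eta_\ell(M_{j-1},\cA)+\eta_\ell(M_j/M_{j-1},\cA).
\]
\end{lem}

\begin{proof}
Choose lattices $\Lambda_\ell\subseteq M_j$, and put $\Lambda'_\ell=\Lambda_\ell\cap M_{j-1}$ and $\cA'=\cA\vee\sigma(M_{j-1})$. By definition,
\[
\eta_\ell(M_j/M_{j-1},\cA)=H_\cA(\Lambda_\ell(1)\,|\,\Lambda_\ell(0)+M_{j-1})=\eta_\ell(M_j,\cA').
\]
For $r>0$ the chain rule and invariance give
\begin{align*}
r\,\eta_\ell(M_j,\cA)
&=H_\cA(\Lambda'_\ell(r)\,|\,\Lambda_\ell(0))+\sum_{k=0}^{r-1}H_\cA(\Lambda_\ell(k+1)\,|\,\Lambda_\ell(k)+\Lambda'_\ell(r))\\
&\le r\,\eta_\ell(M_{j-1},\cA)+\sum_{k=1}^{r}H_\cA(\Lambda_\ell(1)\,|\,\Lambda_\ell(0)+\Lambda'_\ell(k)).
\end{align*}
The terms of the last sum tend to $\eta_\ell(M_j,\cA')$. Dividing by $r$ and letting $r\to\infty$, we obtain the inequality $\le$ in the lemma, for each $\ell$.

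In the other direction, with $L=L(D^\tau)$,
\[
H_\cA(L)=H_\cA(L\cap M_{j-1})+H_\cA(L\,|\,L\cap M_{j-1})\ge H_\cA(L\cap M_{j-1})+H_{\cA'}(L).
\]
Here $L\cap M_{j-1}=\bigcap_\ell\Lambda'_\ell(D^\tau_\ell)$. Applying Lemma \ref{lem:polytope} three times gives
\[
\sum_\ell|\ell|\,\eta_\ell(M_j,\cA)\ge\sum_\ell|\ell|\bigl(\eta_\ell(M_{j-1},\cA)+\eta_\ell(M_j,\cA')\bigr).
\]
Hence equality holds for each $\ell$.
\end{proof}

\subsection{The case of one function field}

\begin{lem}\label{lem:shape}
For $i\in I$ there is a number $\kappa_i(\cA)$ with $\eta_\ell(M_i/M_{i-1},\cA)=\kappa_i(\cA)\lambda_{i,\ell}$ for all $\ell\in\cL$.
\end{lem}

\begin{proof}
Identify $M_i/M_{i-1}$ with $O_i$, use the standard lattices, and abbreviate the two quantities to $\eta_\ell$ and $\lambda_\ell$. The group $O_{i,\ell}(r+1)/O_{i,\ell}(r)$ embeds in the product of the corresponding local quotients, so its order is at most $e^{\lambda_\ell}$. In particular $\eta_\ell=0$ if $\lambda_\ell=0$.

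Fix $\ell$ with $\lambda_\ell>0$. If $\deg D\ge c_1$, then by \eqref{eq:RR} the group $L(D+e_\ell)/L(D)$ has order exactly $e^{\lambda_\ell}$. Its natural embedding in $O_{i,\ell}(D_\ell+1)/O_{i,\ell}(D_\ell)$ is therefore onto, and
\[
H_\cA(L(D+e_\ell)\,|\,L(D))\ge H_\cA(L(D+e_\ell)\,|\,O_{i,\ell}(D_\ell))=\eta_\ell.
\]
Start from $D^\tau$ and decrease only the coordinate $\ell$. We can make $\deg D^\tau/\lambda_\ell-O(1)$ steps before the degree falls below $c_1$. Hence
\[
H_\cA(L(D^\tau))\ge\frac{\eta_\ell}{\lambda_\ell}\deg D^\tau-O(1).
\]
Comparing this with Lemma \ref{lem:polytope}, we find that $\eta_\ell\le\kappa\lambda_\ell$ for every $\ell\in\cL$, where
\[
\kappa=\frac{\sum_{\ell'}|\ell'|\,\eta_{\ell'}}{\sum_{\ell'}|\ell'|\,\lambda_{\ell'}}.
\]
The sum of these inequalities with weights $|\ell|$ is an equality, so each of them is an equality.
\end{proof}

The number $\kappa_i(\cA)$ is non-increasing in $\cA$, because conditional entropy is. Lemmas \ref{lem:add} and \ref{lem:shape} now give part (4) of Theorem \ref{thm:entropy}, and complete its proof.

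\subsection{Measures of prescribed entropy}

It remains to prove Proposition \ref{pro:sharp}. Let $M=\F_2[t^{\pm1},(1+t)^{-1}]$, and let $P_j\subseteq M$ be the space of polynomials of degree less than $j$. Under an invariant measure all rows have the same distribution, and each determines those above it. So for any invariant $\sigma$-algebra $\cA$ on which $T^{e_1}$ has zero entropy, possibly in an extension of the system,
\begin{equation}\label{eq:row}
h_\mu(T^{e_1})=\lim_{j\to\infty}\frac1jH_\cA(P_j).
\end{equation}
We also need a count. If a subgroup $A\subseteq M$ satisfies $t^qA=A$, and $\rho$ is the rank of $A\cap\F_2[t]$ over $\F_2[t^q]$, then
\begin{equation}\label{eq:count}
\dim(A\cap P_j)=\rho j/q+O(1).
\end{equation}
Indeed, a basis is obtained by choosing an element of least degree for each residue class modulo $q$ which occurs among the degrees.

\begin{proof}[Proof of Proposition \ref{pro:sharp}]
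For an open set $U\subseteq\Z_2^2$ and $z\in\Z_2^2$, let $A^U_z$ be the span of the monomials $u^n=t^{n_1}(1+t)^{n_2}$ with $n+z\in U$. Then $A^U_{z+n}=u^{-n}A^U_z$. It follows that the integrals $\int\dim(A^U_z\cap P_j)\,dz$ are superadditive in $j$, so we may define
\[
\delta(U)=\lim_j\frac1j\int\dim(A^U_z\cap P_j)\,dz=\sup_j\frac1j\int\dim(A^U_z\cap P_j)\,dz.
\]
We have $\delta(\emptyset)=0$ and $\delta(\Z_2^2)=1$. The second formula shows that $\delta$ is continuous along increasing unions.

Suppose $U$ is a union of cosets of $q\Z_2^2$, where $q=2^k$. Since $(1+t)^q=1+t^q$, the rank $\rho$ of $A^U_z$ is the dimension of its span over $\F_2(t^q)$, and the monomials from one coset span a line. By \eqref{eq:count}, adding one coset to $U$ increases $\delta$ by at most $2^{-k}$.

Let $\delta_*=1-h/\log2$. Starting from the empty set, for $k=1,2,\dots$ in turn, add cosets of $2^k\Z_2^2$ one at a time for as long as $\delta$ stays at most $\delta_*$. After stage $k$ we have $\delta\ge\delta_*-2^{-k}$, so the union $U$ satisfies $\delta(U)=\delta_*$.

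Choose $z$ uniformly, and then choose $x$ uniformly in $(A^U_z)^\perp$. The law of $(z,x)$ is invariant under the maps $(z,x)\mapsto(z+n,T^nx)$, and by \eqref{eq:row} its entropy in direction $e_1$ is $(1-\delta_*)\log2=h$. Almost every $\Z^2$-ergodic component projects to Haar measure on $\Z_2^2$ and is carried by $\{x\in(A^U_z)^\perp\}$. By \eqref{eq:row} again, its entropy is at most $h$. These entropies average to $h$, so almost all of them equal $h$. The projection of such a component to $X_\triangle$ is the required measure $\mu$.

Finally, suppose that the distribution of $Y_x$ under $\mu$ has an atom. By ergodicity it is then carried by a finite orbit, so for some $q\ge1$ the groups $A_x=Y_x^\perp$ satisfy $t^qA_x=A_x$. By Theorem \ref{thm:main}(1),
\[
H_\cP(P_j)=\log2\int\bigl(j-\dim(A_x\cap P_j)\bigr)\,d\mu(x),
\]
and the integral is a uniform average over that orbit. Now \eqref{eq:row} and \eqref{eq:count} show that $h/\log2$ is rational.
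\end{proof}

\end{document}
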